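\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Qg}{\mathcal Q(1^{4g-4})}

\title{A Tits alternative for straight-line trajectories on periodic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a compact half-translation surface, the straight-line flow is uniquely ergodic in almost every direction. On an infinite regular cover even recurrence is in doubt, and the known criteria mostly concern abelian deck groups. In this paper we prove a Tits alternative for recurrence: a finitely generated linear group $G$ is virtually solvable if and only if, in large genus, all covers of a typical surface with deck group inside $G$ are recurrent in almost every direction. These recurrent covers can have exponential growth and no closed trajectories. The proof combines a dichotomy, valid for the characteristic covers of every surface, with the failure of faithfulness of the Magnus representation. We also treat nilpotent covers in every stratum, and those of the compact quotient of the Mucube. Finally, we show that exceptional surfaces exist, by building a $\ZZ^d$-periodic square-tiled half-translation surface on which every trajectory escapes.
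\end{abstract}

\tableofcontents

\section{Introduction}

The typical behavior of straight lines on a compact flat surface has been understood since the work of Kerckhoff--Masur--Smillie \cite{KMS}: on every translation surface, almost every direction is uniquely ergodic. For a \emph{periodic} surface, by which we mean an infinite regular cover of a compact one, a more basic question comes first. Does a typical trajectory come back?

For $\ZZ$-covers of translation surfaces, Hooper--Weiss \cite{HW} showed that drift is the only obstruction. In higher rank, Avila--Hubert \cite{AH} found a sufficient condition in terms of cylinders and used it to prove recurrence of the periodic wind-tree model. Fr\k{a}czek--Hubert \cite{FH} then treated more general wind-tree models. Recently, Oliveira--Ram\'irez--Sadanand--Shrestha \cite{ORSS} characterized the periodic directions of the Mucube, a $\ZZ^3$-periodic half-translation surface, and asked how a typical trajectory behaves \cite[Question 1]{ORSS}.

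In this paper we study the recurrence part of that question for periodic half-translation surfaces in general, allowing non-abelian deck groups. The answer does not depend on rank or on volume growth. For linear groups, the dividing line is the one in the Tits alternative.

\subsection{Main results}

A \emph{compact half-translation surface} $X$ will mean a closed Riemann surface with a holomorphic quadratic differential that is not a square. Almost every such surface of genus $g$ lies in the principal stratum $\Qg$, where all cone angles are $3\pi$, as they are on the Mucube. All covers are unbranched. For a normal subgroup $K\le\pi_1(X)$, let $X_K$ be the associated cover and $d$ its flat metric.

A \emph{trajectory} is a unit-speed straight line $\gamma$ that avoids the cone points. It is \emph{recurrent} if $\liminf_{t\to\infty}d(\gamma(0),\gamma(t))=0$. A surface is recurrent in a direction if almost every trajectory in that direction is recurrent.

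\begin{theorem}[Tits alternative]\label{thm:tits}
For a finitely generated linear group $G$, over any field, the following are equivalent.
\begin{enumerate}
\item $G$ is virtually solvable.
\item For all large $g$ and almost every $X\in\Qg$, every regular cover of $X$ whose deck group embeds in $G$ is recurrent in almost every direction.
\item The conclusion of (2) holds for one value of $g\ge2$.
\end{enumerate}
\end{theorem}

The main implication is (1)$\Rightarrow$(2), which we prove in a sharper form.

\begin{definition}\label{def:strong}
A cover is \textbf{strongly recurrent} if there is $\beta<1$ such that, in almost every direction $\theta$,
\begin{enumerate}
\item[(a)] almost every trajectory satisfies $\liminf_{t\to\infty}t\cdot d(\gamma(0),\gamma(t))<\infty$, and
\item[(b)] every trajectory satisfies $d(\gamma(0),\gamma(t))\le C_\theta(1+t)^\beta$.
\end{enumerate}
\end{definition}

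Write $A'=[A,A]$, and let $L_1(A)=A$, $L_{s+1}(A)=[A,L_s(A)]$ be the lower central series. We say that a group has \emph{type $(n,s)$} if it has a normal subgroup $G_0$ of index at most $n$ with $L_s(G_0')=1$.

\begin{theorem}[Recurrence on solvable covers]\label{thm:solvable}
Let $n,s\ge1$ and $g\ge2n^2+1$. There is a finite union $\mathcal E$ of proper affine invariant submanifolds of $\Qg$ with the following property. If $X\notin\mathcal E$, then every regular cover of $X$ whose deck group has type $(n,s)$ is strongly recurrent.
\end{theorem}

\begin{remark}
Metabelian groups have type $(1,2)$. So in every genus $g\ge3$ the theorem applies to free metabelian groups, to the Baumslag--Solitar groups $BS(1,m)$, and to the lamplighter groups $(\ZZ/2\ZZ)\wr\ZZ^d$. It also applies to the lift of a genus three Heegaard surface of a torus bundle over the circle to the universal cover of the bundle. Such lifts are the analogues of the Mucube in Nil and Sol geometry.
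\end{remark}

\begin{remark}\label{rem:noclosed}
Let $\Pi=\pi_1(X)$. If $K\le L_3(\Pi)$, for instance $K=\Pi''$, then $X_K$ has no closed trajectory. Indeed, a closed trajectory covers an essential simple closed curve of $X$. A non-separating curve has infinite order in homology, and a separating one has infinite order in a Heisenberg quotient. The recurrence in Theorem~\ref{thm:solvable} therefore does not come from cylinders.
\end{remark}

What replaces the cylinder is a \emph{bigon}: a pair of non-parallel straight segments, free of cone points, with the same two endpoints. The segments may also cross elsewhere.

\begin{theorem}[Dichotomy for characteristic covers]\label{thm:dichotomy}
Let $Y$ be any compact half-translation surface and $K$ a characteristic subgroup of $\pi_1(Y)$.
\begin{enumerate}
\item If $Y_K$ contains a bigon, then $Y_K$ is strongly recurrent.
\item Otherwise every infinite trajectory of $Y_K$, in every direction, eventually leaves every compact set for good.
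\end{enumerate}
\end{theorem}

For nilpotent groups we can find bigons in every stratum, and on the quotient of the Mucube.

\begin{theorem}[Recurrence on nilpotent covers]\label{thm:nilpotent}
Fix $s\ge1$.
\begin{enumerate}
\item In each connected component of each stratum of half-translation surfaces there is a finite union of proper affine invariant submanifolds outside which all nilpotent covers of class at most $s$ are strongly recurrent.
\item Every nilpotent cover of the genus three quotient of the Mucube is strongly recurrent. The Mucube is one of these covers.
\end{enumerate}
\end{theorem}

The exceptional set in part (1) cannot be removed, even for abelian covers.

\begin{theorem}[Escape in every direction]\label{thm:escape}
For every $\varepsilon>0$ there are a compact square-tiled half-translation surface and constants $c,C>0$ such that every trajectory on its maximal abelian cover satisfies
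\[
d(\gamma(0),\gamma(t))\ge c\,t^{1-\varepsilon}-C\qquad(t\ge0).
\]
\end{theorem}

\subsection{Related results in other settings}

By a theorem of Varopoulos \cite{Va}, simple random walk on a finitely generated group is recurrent exactly when the group is virtually $\ZZ^d$ with $d\le2$. For the geodesic flow on $\ZZ^d$-covers of a closed hyperbolic surface, Rees \cite{Re} found the same threshold. Theorem~\ref{thm:tits} is a counterpart of these results for straight lines, with a much larger class of recurrent groups.

The closest earlier work is that of Avila--Hubert \cite{AH}. They renormalize by the Teichm\"uller flow and look for a cylinder whose core curve is invisible to an invariant subbundle of cohomology. Our proof of Theorem~\ref{thm:dichotomy}(1) adapts their idea. In strata that contain a separating cylinder, almost sure recurrence on abelian covers already follows from their criterion. Berk--Lanneau \cite{BL} recently proved ergodicity for typical abelian covers of typical half-translation surfaces in most strata. Their covers are branched at the ends of generic slits, so they are different from ours. We know of no earlier recurrence theorem for typical surfaces and solvable deck groups of exponential growth.

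The algebraic input to Theorem~\ref{thm:solvable} is Suzuki's discovery \cite{Su} that the Magnus representation has a kernel, as strengthened by Church--Farb \cite{CF}. The filtration of that kernel used in Lemma~\ref{lem:magnus} was studied by McNeill \cite{Mc}. The implication (3)$\Rightarrow$(1) of Theorem~\ref{thm:tits} is an easy use of the ``no waves'' condition from the theory of handlebodies; compare Kerckhoff \cite{Ke}. Theorem~\ref{thm:escape} starts from the Eierlegende Wollmilchsau of Forni \cite{Fo} and Herrlich--Schmith\"usen \cite{HS}.

\subsection{Further remarks/questions on periodic surfaces}

Our results concern recurrence and displacement. They do not decide ergodicity, and they do not identify the exceptional surfaces. The surfaces of Theorem~\ref{thm:escape} have all cone angles equal to $4\pi$, so the following remains open.

\begin{question}
Is there a surface with simple zeros whose maximal abelian cover contains no bigon? Is there a triply periodic surface built from faces of unit cubes that is transient in almost every direction?
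\end{question}

The bound on the genus in Theorem~\ref{thm:solvable} is used to find a subsurface on which a finite quotient is trivial.

\begin{question}
Does Theorem~\ref{thm:solvable} hold for $g\ge3$ and arbitrary $n$?
\end{question}

\subsection{Structure}

The paper has two parts. Part~\ref{part:geometric} is about flat geometry. After recalling background in Section~\ref{sec:prelim1}, we prove Theorem~\ref{thm:dichotomy} in Section~\ref{sec:bigons} and Theorem~\ref{thm:nilpotent} in Section~\ref{sec:nilpotent}. Part~\ref{part:algebraic} asks which deck groups force a bigon. Section~\ref{sec:prelim2} collects facts on laminations and mapping class groups, and Section~\ref{sec:curves} constructs crossing simple curves that agree in a solvable quotient. We deduce Theorems~\ref{thm:solvable} and~\ref{thm:tits} in Section~\ref{sec:characterization}. Section~\ref{sec:escape} proves Theorem~\ref{thm:escape}.

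\part{Geometric Criterion}\label{part:geometric}

A bigon survives both linear maps and small deformations of the surface. We use these two facts to turn a single bigon into close returns at infinitely many scales. We then produce the first examples of bigons from affine maps.

\section{Preliminaries for Part \ref{part:geometric}}\label{sec:prelim1}

Directions on a half-translation surface $Y$ are defined modulo $\pi$. The unit vectors in a fixed direction make up the regular points of the orientation double cover $\widehat Y$, a connected translation surface. The straight-line flow acts there, and ``almost every trajectory'' refers to its area measure.

We normalize the area in each stratum. Let $g_\tau=\operatorname{diag}(e^\tau,e^{-\tau})$, and let $r_\theta$ be the rotation that makes the direction $\theta$ vertical. We use the following theorems, in the form they take for half-translation surfaces after passing to $\widehat Y$.

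\begin{theorem}\label{thm:cited}~
\begin{enumerate}
\item \emph{(Eskin--Mirzakhani--Mohammadi \cite{EM,EMM})} A closed $\SL_2(\RR)$-invariant subset of a stratum is a finite union of affine invariant submanifolds. Those properly contained in a component have measure zero.
\item \emph{(Chaika--Eskin \cite{CE})} For every $Y$ and almost every $\theta$, the ray $(g_\tau r_\theta Y)_{\tau\ge0}$ equidistributes with respect to a probability measure that is independent of $\theta$ and whose support is $\overline{\SL_2(\RR)Y}$.
\item \emph{(Kerckhoff--Masur--Smillie \cite{KMS})} For every $Y$, the flow on $\widehat Y$ is ergodic in almost every direction.
\end{enumerate}
\end{theorem}

We also need one fact from group theory.

\begin{lemma}\label{lem:stability}
Let $\Gamma$ act by automorphisms on a group $A$, and let $B\le A$ be characteristic. If $\Gamma$ acts trivially on $A/B$ and on $B/B'$, then its image in $\operatorname{Aut}(A/L_s(B))$ is nilpotent for every $s$.
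\end{lemma}

\begin{proof}
Each $L_k(B)/L_{k+1}(B)$ is an equivariant quotient of a tensor power of $B/B'$, so $\Gamma$ acts trivially on it. By Kaloujnine's theorem \cite{Ka}, a group of automorphisms acting trivially on the factors of a finite series of normal subgroups is nilpotent.
\end{proof}

\section{Bigons and recurrence}\label{sec:bigons}

Throughout this section $K$ is characteristic. Hence the cover $Z_K$ is defined, with no choice of marking, for every surface $Z$ in the stratum of $Y$.

\begin{lemma}\label{lem:proper}
If $Y_K$ has an infinite trajectory that meets some compact set at arbitrarily large times, then $Y_K$ contains a bigon.
\end{lemma}

\begin{proof}
A closed trajectory lies in a cylinder. In a cylinder, two segments leaving the same point with small slopes $\epsilon$ and $2\epsilon$ relative to the core meet again, and they form a bigon.

Suppose that $\gamma$ is not closed and that $\gamma(t_m)\to z$ with $t_m\to\infty$. There are finitely many short segments perpendicular to $\gamma$ issuing from $z$, even if $z$ is a cone point. Each close passage crosses one of them, so $\gamma$ crosses the same one at two distinct regular points. The two subsegments joining these points form a bigon.
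\end{proof}

Given $0<c<C$, call a vertical unit vector $v\in\widehat Z$ \emph{returning} if its trajectory, lifted to $Z_K$, reaches at some time in $[c,C]$ a point joined to its starting point by a horizontal segment of length at most $C$.

\begin{lemma}\label{lem:returning}
Suppose that $Y_K$ contains a bigon. There are an open subset $U$ of the stratum meeting $\SL_2(\RR)Y$, and constants $c,C,C_1,a>0$, such that for every $Z\in U$
\begin{enumerate}
\item the returning vectors contain a set of area $a$, and
\item every oriented vertical segment of length $C_1$ contains a returning tangent vector.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply an element of $\SL_2(\RR)$ to get a surface $Y_0$ on which one side of the bigon is vertical and the other is horizontal. The sides avoid the cone points and are transverse at both ends. Prolong them slightly. On a surface $Z$ near $Y_0$, and from a point near the first vertex, the vertical and horizontal segments follow the old sides and cross near the second vertex. The loop they form is freely homotopic to the old one, so it closes up in $Z_K$. Thus, for suitable $c$ and $C$, all vectors in a small open disc $D_Z\subset\widehat Z$ are returning, where $D_Z$ has fixed radius and varies continuously with $Z$. This gives (1).

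Replacing $Y_0$ by a small rotation of it, we may assume that it has no vertical saddle connection. Suppose that (2) fails for every $C_1$ and every neighborhood of $Y_0$. Then there are $Z_m\to Y_0$ and vertical segments in $\widehat Z_m$ that miss $D_{Z_m}$ and whose lengths tend to infinity. A subsequence converges to an infinite vertical path in $\widehat Y_0$ that misses $D_{Y_0}$. This path meets at most one cone point, so it contains a regular ray. Such a ray is dense, since there are no vertical saddle connections. This is a contradiction.
\end{proof}

We can now prove the dichotomy.

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Part (2) is Lemma~\ref{lem:proper}. For part (1), take $U$ from Lemma~\ref{lem:returning}. Call $\tau\ge0$ \emph{good} for $\theta$ if $g_\tau r_\theta Y\in U$. By Theorem~\ref{thm:cited}, there is $\kappa>0$ such that for almost every $\theta$ the good times have lower density at least $\kappa$ and the flow on $\widehat Y$ is ergodic. Fix such a $\theta$ and make it vertical. At a good time $\tau$, a returning vector of $g_\tau r_\theta Y$ gives a trajectory of $Y_K$ that comes within $Ce^{-\tau}$ of its starting point at a time in $[ce^\tau,Ce^\tau]$.

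\emph{Property (a).} Let $R\subset\widehat Y$ be the set of vectors with bi-infinite trajectory for which $\liminf t\cdot d(\gamma(0),\gamma(t))<\infty$. It contains almost every vector that is returning along an unbounded set of good times, so its area is at least $a$.

The set $R$ is invariant under the flow. To see this, fix $t'$ and let $\gamma(t)$ be very close to $\gamma(0)$. The velocities at these two points agree up to a sign $\pm$, and the two strands run parallel for time $|t'|$ in both senses without meeting a cone point. Hence $d(\gamma(t'),\gamma(t\pm t'))\le d(\gamma(0),\gamma(t))$. By ergodicity, $R$ has full measure.

\emph{Property (b).} Let $I$ be an oriented vertical segment in $Y_K$ and let $\tau$ be good. Travel along $I$ until the first returning vector. If its returning segment is contained in $I$, erase that segment, replace it by the horizontal shortcut, and repeat from its end. Each shortcut has length at most $C$. Each erased segment has length at least $ce^\tau$ and follows a wait of at most $C_1e^\tau$. The piece left at the end has length at most $C_2e^\tau$, where $C_2=C+C_1$. So, with $p=c/(c+C_1)$, we erase at most $|I|/(ce^\tau)$ segments, of total length at least $p(|I|-C_2e^\tau)$.

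Now start from a vertical segment of large length $T$. Fix a constant $\Delta$, to be chosen below, and put $\tau_0=\log T$. We can choose good times $\tau_1>\dots>\tau_J\ge0$ with $\tau_j-\tau_{j+1}\ge\Delta$ for $0\le j<J$ and $J\ge\kappa(\log T)/(4\Delta)$. At step $j$, apply the erasing procedure at time $\tau_j$ to each surviving vertical piece.

Let $\ell_j$ be the total length of the pieces after step $j$. Let $n_j$ be their number, counting empty ones, and put $m_j=n_je^{\tau_j}$. Then $\ell_0=m_0=T$, and
\[
\ell_{j+1}\le(1-p)\ell_j+C_2e^{-\Delta}m_j,\qquad m_{j+1}\le e^{-\Delta}m_j+\ell_j/c .
\]
Put $V_j=\ell_j+\frac{pc}{2}m_j$. If $\Delta$ is large in terms of $p,c,C_2$, these inequalities give $V_{j+1}\le(1-p/2)V_j$. The original endpoints are joined by the surviving pieces together with $n_J-1\le m_J$ shortcuts. Their distance is therefore at most
\[
\ell_J+Cm_J=O\big((1-p/2)^JT\big)=O(T^\beta),
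\]
where $\beta<1$ does not depend on $\theta$.
\end{proof}

Covering maps do not increase distances, so strong recurrence passes from $X_K$ to every intermediate cover. The next corollary reduces our theorems about strata to finding one surface.

\begin{corollary}\label{cor:exceptional}
Let $\mathcal C$ be a component of a stratum. Let $\mathcal K$ be a finite family of normal subgroups of the surface group that is permuted by all automorphisms. Suppose that for one $X\in\mathcal C$ all the covers $X_K$, $K\in\mathcal K$, contain bigons. Then the same holds for all $X\in\mathcal C$ outside a finite union of proper affine invariant submanifolds.
\end{corollary}

\begin{proof}
The condition is $\SL_2(\RR)$-invariant, and it is open by the first paragraph of the proof of Lemma~\ref{lem:returning}. Apply Theorem~\ref{thm:cited}(1) to its complement.
\end{proof}

\section{Nilpotent covers and the Mucube}\label{sec:nilpotent}

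In the next lemma the surface may have poles.

\begin{lemma}\label{lem:affine}
Let $Y$ be a square-tiled half-translation surface and $\Sigma$ a set of cone points, possibly empty. Let $z$ be the center of a square. Let $\Gamma$ be a non-abelian free group of affine homeomorphisms whose derivatives embed it in $\mathrm{PSL}_2(\ZZ)$. Suppose that $\Gamma$ fixes $z$, preserves $\Sigma$, and acts trivially on $H_1(Y\setminus\Sigma)$. Then for every $s$ there is a bigon in $Y$ whose loop lies in $L_s(\pi_1(Y\setminus\Sigma))$.
\end{lemma}

\begin{proof}
Let $A=\pi_1(Y\setminus\Sigma,z)$. By Lemma~\ref{lem:stability} with $B=A$, some $f\ne1$ in $\Gamma$ acts trivially on $A/L_s(A)$. Its derivative moves the horizontal or the vertical direction. Let $\gamma$ be the closed trajectory through $z$ in a direction that is moved. Then $\gamma$ and $f(\gamma)$ are non-parallel straight loops at $z$ that agree modulo $L_s(A)$.
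\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nilpotent}]
By Theorem~\ref{thm:dichotomy} and Corollary~\ref{cor:exceptional}, it is enough to find a bigon whose loop lies in $L_{s+1}(\pi_1X)$, on one surface $X$ of the given component for part (1) and on the quotient of the Mucube for part (2).

(Part (1)) Let $P$ be the pillowcase, the quotient of $\RR^2/(2\ZZ)^2$ by $\pm\mathrm{Id}$, and let $\Sigma$ be its four poles. The matrices $\left[\begin{smallmatrix}1&4\\0&1\end{smallmatrix}\right]$ and $\left[\begin{smallmatrix}1&0\\4&1\end{smallmatrix}\right]$ generate a free group that fixes $(\frac12,\frac12)$ and each pole. It acts trivially on $H_1(P\setminus\Sigma)$, which is generated by loops around the poles. Lemma~\ref{lem:affine} gives a bigon in $P$ with loop in $L_{s+1}(\pi_1(P\setminus\Sigma))$. Let $P_0$ be the complement of four small discs around the poles, chosen to miss this bigon.

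Every component contains a surface consisting of a single horizontal cylinder \cite{La}. Since the differential is not a square, some saddle connection appears twice on one boundary circle of the cylinder. The two circles have equal length, so each of them carries such a saddle connection. Choose one on each circle. Multiply all horizontal lengths by a small $\epsilon$, and then lengthen the two chosen saddle connections equally until the circumference is $2$. Set the height to $1$. Choose the twist so that, on both circles, the gaps between the two long sides lie near the horizontal coordinates $0$ and $1$.

This deformation stays in the component. Away from those four gaps, the gluings of the resulting surface $X_\epsilon$ converge to the gluings of $P$. So for small $\epsilon$ there is an almost isometric embedding $P_0\to X_\epsilon$, and the bigon persists by transversality. Its loop lies in the image of $L_{s+1}(\pi_1P_0)$, which is contained in $L_{s+1}(\pi_1X_\epsilon)$.

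(Part (2)) We use the description of the quotient $X$ in \cite{ORSS}. It has three horizontal and three vertical cylinders, each of circumference $4$ and height $1$, and all six lift to cylinders of the Mucube. The kernel of $H_1(X)\to\ZZ^3$ is spanned by the three horizontal core curves. These are disjoint, so any two of the six core curves have algebraic intersection number zero. Hence the horizontal and vertical affine multitwists commute on $H_1(X)$.

The squares of these multitwists fix the center of every square. Their derivatives $\left[\begin{smallmatrix}1&8\\0&1\end{smallmatrix}\right]$ and $\left[\begin{smallmatrix}1&0\\8&1\end{smallmatrix}\right]$ generate a free group. Apply Lemma~\ref{lem:affine} to its commutator subgroup, with $\Sigma=\emptyset$.
\end{proof}

\part{Algebraic Characterization}\label{part:algebraic}

To go beyond nilpotent groups we set the flat structure aside. We find two crossing simple closed curves that a solvable quotient cannot tell apart, and only afterwards choose a flat surface on which nearby leaves are straight. At the end we turn to a surface on which no bigon can exist.

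\section{Preliminaries for Part \ref{part:algebraic}}\label{sec:prelim2}

Let $S$ be a closed hyperbolic surface of genus $g$, and let $\Pi=\pi_1(S)$ act on $\mathbb H^2$. Let $\PML$ be the space of projective measured laminations. By a leaf of a lamination we mean a leaf of its lift to $\mathbb H^2$. We use the following standard facts \cite{FLP,GM,Le,MP}.

\begin{enumerate}
\item[(L1)] If $\lambda_m\to\lambda$, then every leaf of $\lambda$ is a limit of leaves of the $\lambda_m$. The minimal laminations whose complementary regions are ideal triangles are dense in $\PML$. We call them \emph{generic}.
\item[(L2)] A pseudo-Anosov mapping class acts on $\PML$ with north--south dynamics. The pairs of attracting and repelling points are dense in $\PML\times\PML$.
\item[(L3)] The vertical foliation of a marked half-translation surface determines a point of $\PML$, continuously. Each bi-infinite vertical trajectory in the universal cover stays a bounded distance from a leaf, and the leaves arising in this way are dense among all leaves.
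\item[(L4)] Two generic laminations with different supports are the vertical and horizontal laminations of a surface in $\Qg$.
\item[(L5)] Suppose that a measured lamination meets the three cuffs of a geodesic pair of pants with weights satisfying the strict triangle inequalities. Then each of its arcs in the pair of pants joins two different cuffs.
\end{enumerate}

Let $F$ be a compact surface of genus two with one boundary component. Let $A=\pi_1(F)$, with base point on the boundary, and let $\delta\in A$ be the boundary loop. The group $\operatorname{Mod}(F)$ of mapping classes fixing the boundary acts faithfully on $A$. Its \emph{Magnus kernel} is the subgroup acting trivially on $A/A''$.

\begin{theorem}\label{thm:groups}~
\begin{enumerate}
\item \emph{(Church--Farb \cite{CF})} The Magnus kernel of $F$ is not finitely generated.
\item \emph{(Birman--Lubotzky--McCarthy \cite{BLM})} Solvable subgroups of $\operatorname{Mod}(F)$ are finitely generated.
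\item \emph{(Tits \cite{Ti}; Lie--Kolchin--Mal'cev \cite{We})} A finitely generated linear group either contains a non-abelian free group or is virtually solvable. In the second case it has type $(n,s)$ for some $n$ and $s$.
\end{enumerate}
\end{theorem}

\section{Simple curves that agree in solvable quotients}\label{sec:curves}

We begin on the subsurface $F$.

\begin{lemma}\label{lem:magnus}
For every $s\ge2$ there are $f\in\operatorname{Mod}(F)$ and a standard generator $a$ of $A$ such that $f(a)\equiv a$ modulo $L_s(A')$ and $f(a)\notin a\langle\delta\rangle$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:stability} with $B=A'$, the Magnus kernel acts on $A/L_s(A')$ through a nilpotent group. It is not itself nilpotent, by Theorem~\ref{thm:groups}(1) and (2). So some $f\ne1$ acts trivially on $A/L_s(A')$. Choose a standard generator $a$ with $f(a)\ne a$. If $f(a)=a\delta^m$, then $\delta^m\in A''\le L_3(A)$. Since $\delta$ has infinite order in $A/L_3(A)$, this forces $m=0$, a contradiction.
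\end{proof}

The two loops $a$ and $f(a)$ need not have crossing axes. The remedy is to run along $a$ twice, in opposite senses.

\begin{proposition}\label{prop:crossing}
Suppose that $F\subset S$ and $g\ge3$. Let $K$ be a normal subgroup of $\Pi$ containing $L_s(A')$, where $s\ge2$. Then there are $\alpha,\beta\in\Pi$, represented by simple closed curves, such that $\alpha\equiv\beta$ modulo $K$ and the axes of $\alpha$ and $\beta$ cross.
\end{proposition}

\begin{proof}
Let $F^c$ be the complementary subsurface, which has positive genus, and let $B=\pi_1(F^c)$. Thus $\Pi=A*_{\langle\delta\rangle}B$. Take $f$ and $a$ from Lemma~\ref{lem:magnus}, put $a'=f(a)$, and extend $f$ by the identity on $F^c$.

Represent $a$ by a properly embedded arc in $F$, and take two parallel copies of it. Their two initial points and their two terminal points form unlinked pairs on $\partial F$. Two parallel copies of an essential arc in $F^c$ also have unlinked pairs of endpoints. We may therefore arrange that one copy joins the terminal points and the other joins the initial points. The result is a simple closed curve representing
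\[
\alpha=a\,u\,a^{-1}v,\qquad u,v\in B\setminus\langle\delta\rangle .
\]
Put $\beta=f(\alpha)=a'u\,a'^{-1}v$. This is also simple, and $\alpha\equiv\beta$ modulo $K$.

It remains to locate the axes. Take $\partial F$ to be geodesic, and let $D$ be the axis of $\delta$. It separates a lift $\widetilde F$ of $F$, with stabilizer $A$, from a lift of $F^c$, with stabilizer $B$. Let $I$ be the open interval at infinity on the side of $D$ containing $\widetilde F$. For $x\in A\setminus\langle\delta\rangle$, let $J(x)\subset I$ be the open interval cut off by $xD$ on the side away from $\widetilde F$.

The word $aua^{-1}v$ is cyclically reduced in the amalgam. So the axis of $\alpha$ crosses in succession the lines
\[
\dots,\quad v^{-1}aD,\quad v^{-1}D,\quad D,\quad aD,\quad auD,\quad\dots
\]
Its endpoints therefore lie in $J(a)$ and $v^{-1}J(a)$. In the same way, those of $\beta$ lie in $J(a')$ and $v^{-1}J(a')$.

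The intervals $J(a)$ and $J(a')$ are disjoint because $a'\notin a\langle\delta\rangle$. The intervals $I$ and $v^{-1}I$ are disjoint because $v\notin\langle\delta\rangle$. Finally, $v^{-1}$ preserves the orientation of the circle, so $J(a)$ and $J(a')$ occur in $I$ in the same order as their translates occur in $v^{-1}I$. The endpoints of the two axes thus alternate around the circle.
\end{proof}

To deal with subgroups of finite index, we place $F$ where a given finite quotient cannot see it. The pigeonhole argument below is in the style of Dunfield--Thurston \cite{DT}.

\begin{lemma}\label{lem:handles}
Let $N$ be a normal subgroup of $\Pi$ of index at most $n$, and let $g\ge2n^2+1$. Then $S$ contains a subsurface $F$ of genus two with one boundary component and with $\pi_1(F)\le N$.
\end{lemma}

\begin{proof}
Consider $n$ disjoint oriented simple closed curves in a connected subsurface, whose union does not separate it. Join a base point to the left side of each curve by disjoint arcs. Number the resulting loops $c_1,\dots,c_n$ according to the cyclic order of the arcs. Each product $c_{i+1}\cdots c_j$ is then freely homotopic to a simple closed curve, the band sum of these curves along the arcs. Two of the $n+1$ elements $1,c_1,c_1c_2,\dots,c_1\cdots c_n$ agree in $\Pi/N$. So one of the band sums lies in $N$.

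Let $W\subset S$ have genus $n^2$ and one boundary component. Choose in $W$ disjoint subsurfaces $W_1,\dots,W_n$, each of genus $n$ with one boundary component. By the preceding paragraph, $W_k$ contains a simple closed curve $x_k$ that lies in $N$ and is non-zero in homology. Choose a simple closed curve $y_k\subset W_k$ meeting $x_k$ once.

Apply the same argument to $y_1,\dots,y_n$ in $W$, using arcs that avoid all the $x_k$. We obtain a band sum $y$ that lies in $N$ and meets some $x_j$ exactly once. A regular neighborhood of $x_j\cup y$ is a one-holed torus whose fundamental group lies in $N$. Carry this out in two disjoint copies of $W$, and join the two tori by a band.
\end{proof}

\section{Characterization of recurrent linear groups}\label{sec:characterization}

We now pass from curves back to flat surfaces. For a normal subgroup $K\le\Pi$, let $U_K\subset\PML\times\PML$ be the set of pairs $(\lambda,\mu)$ with the following property: there are a leaf $\ell$ of $\lambda$, a leaf $m$ of $\mu$ and an element $k\in K$ such that $km\ne m$ and $\ell$ crosses both $m$ and $km$.

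\begin{proposition}\label{prop:dense}
Let $N$ be a normal subgroup of $\Pi$ of index at most $n$, let $g\ge2n^2+1$ and $s\ge2$, and put $K=L_s(N')$. Then $U_K$ is open and dense.
\end{proposition}

\begin{proof}
Openness follows from (L1).

Take $F$ from Lemma~\ref{lem:handles}. Then $L_s(A')\le K$, so Proposition~\ref{prop:crossing} provides $\alpha$ and $\beta$. Let $\ell$ and $m$ be their axes, and put $k=\alpha\beta^{-1}\in K$. Then $km=\alpha m$. This line crosses $\alpha\ell=\ell$, and it does so at a different point from $m$. Hence the pair of simple closed curves $(\alpha,\beta)$ lies in $U_K$, and $U_K$ contains a non-empty open product $V_1\times V_2$.

Let $W_1\times W_2$ be any non-empty open product. By (L2) there is a pseudo-Anosov $\phi$ with attracting point in $W_1$ and repelling point in $V_2$. There are finitely many subgroups of a given index, so after taking a power we may assume that $\phi$ preserves $N$. It then preserves $K$ and $U_K$. Choose $\lambda\in V_1$ and $\mu\in W_2$ that are not fixed by $\phi$. For large $j$ we have $(\lambda,\phi^{-j}\mu)\in V_1\times V_2$. The image of this pair under $\phi^j$ lies in $U_K\cap(W_1\times W_2)$.
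\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solvable}]
We may assume that $s\ge2$. Let $N$ range over the finitely many normal subgroups of $\Pi$ of index at most $n$, and put $K_N=L_s(N')$. By Proposition~\ref{prop:dense} and (L1), some pair $(\lambda,\mu)$ of generic laminations with different supports lies in every $U_{K_N}$. Let $X\in\Qg$ be the surface given by (L4).

Fix $N$. By (L3), and because crossing is an open condition, the universal cover of $X$ contains a vertical trajectory $\ell$ and a horizontal trajectory $m$ such that $\ell$ meets both $m$ and $km\ne m$, for some $k\in K_N$. Call the meeting points $z$ and $z'$. They are distinct, since $m$ and $km$ are disjoint. Also $z'\ne kz$, since otherwise $X$ would have a closed vertical trajectory. The segments $[z,z']\subset\ell$ and $[z,k^{-1}z']\subset m$ project to a bigon in $X_{K_N}$.

By Corollary~\ref{cor:exceptional}, there is a finite union $\mathcal E$ of proper affine invariant submanifolds such that, for $X\notin\mathcal E$, every $X_{K_N}$ contains a bigon. The finite cover $Y=X_N$ has simple zeros, so its differential is not a square, and $K_N$ is characteristic in $\pi_1(Y)=N$. By Theorem~\ref{thm:dichotomy}, $X_{K_N}=Y_{K_N}$ is strongly recurrent.

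Finally, let $\rho\colon\Pi\to G$ be a homomorphism to a group of type $(n,s)$, and put $N=\rho^{-1}(G_0)$. Then $N$ is normal of index at most $n$, and $K_N\le\ker\rho$. So $X_{\ker\rho}$ is covered by $X_{K_N}$ and is strongly recurrent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tits}]
The implication (1)$\Rightarrow$(2) follows from Theorems~\ref{thm:groups}(3) and~\ref{thm:solvable}, and (2)$\Rightarrow$(3) is trivial.

Suppose that (1) fails, and fix any $g\ge2$. Then $G$ contains a free group of rank $g$. Choose a pants decomposition of $S$. Collapsing $S$ onto the dual graph gives a surjection from $\Pi$ onto a free group of rank $g$. Let $K$ be its kernel.

Let $O\subset\PML$ be the set of laminations that satisfy the strict triangle inequalities in every pair of pants. This set is open and non-empty. By (L5), each leaf of a lamination in $O$ maps to a bi-infinite path without backtracking in the universal cover of the dual graph. Both ends of the leaf therefore escape in the cover $S_K$. By (L3), so do both ends of every bi-infinite trajectory of $X_K$, whenever the lamination of $X$ in its direction lies in $O$.

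This last condition holds on a non-empty open set of pairs consisting of a marked surface in $\Qg$ and a direction. By Fubini's theorem, (3) fails.
\end{proof}

\section{Exhibiting a surface whose trajectories all escape}\label{sec:escape}

The idea behind Theorem~\ref{thm:escape} is to build a surface that looks like a translation surface over long distances, with a half-turn spread out around a long ring. It carries a closed complex form whose integral along a trajectory turns only slightly from one scale to the next, like a nearly straight Koch curve.

\subsection{The surface and the form}

Let $Q=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ be the quaternion group. The Eierlegende Wollmilchsau $E$ is the genus three translation surface with one unit square for each $x\in Q$. The right neighbor of $x$ is $x\mathbf i$ and its upper neighbor is $x\mathbf j$.

Let $\sigma$ rotate the square $x$ by $\pi$ and place it on the square $\mathbf kx\mathbf k^{-1}=\pm x$. This is an involution of $E$ with derivative $-\mathrm{Id}$. On the $2\times2$ torus obtained by identifying $x$ with $-x$, it rotates each square about its center, and so it fixes no vertex and no edge. Its fixed points in $E$ are thus the centers of the four squares $\pm1,\pm\mathbf k$. By the Riemann--Hurwitz formula, $E/\sigma$ is a torus.

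In that torus choose an essential annulus avoiding the branch points and the images of the cone points. After pushing it across a branch point if necessary, its preimage $\mathcal A\subset E$ is connected. Choose a smooth map from the torus to $\RR/\ZZ$ that is constant outside the annulus and has degree one across it.

The pullback of this map defines a $\ZZ$-cover $\widetilde E\to E$. The cover is connected, because a double cover with a branch point is surjective on fundamental groups. We obtain a deck generator $T$, a function $h\colon\widetilde E\to\RR$, and a lift of $\sigma$ commuting with $T$, such that $h\circ T=h+1$ and $h\circ\sigma=h$. For $N\ge1$ put
\[
X_N=\widetilde E/\langle\sigma T^N\rangle,\qquad\tau=\pi/N .
\]
The action is free and its generator has derivative $-\mathrm{Id}$. So $X_N$ is a half-translation surface tiled by $8N$ squares, and its differential is not a square.

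Let $\omega=dx+dy$. The map $\sigma$ negates $\omega$ and preserves the oriented core of $\mathcal A$, so $\omega$ is exact on $\mathcal A$. Choose a smooth function $f$ on $E$ with $df=\omega$ on $\mathcal A$ and $f\circ\sigma=-f$. On $\widetilde E$ define
\[
\eta=e^{i\tau h}\,(\omega+i\tau f\,dh).
\]
Then $d\eta=i\tau e^{i\tau h}\,dh\wedge(\omega-df)=0$. Both $\sigma$ and $T^N$ negate $\eta$, so it descends to a closed form on $X_N$. On the maximal abelian cover of $X_N$ it is the differential of a Lipschitz function. Our task is to bound its integral along straight segments from below. In the rest of the section, implied constants depend only on $E$, $h$ and $f$.

\subsection{Standard words}

Given a word $w$ in two letters $a,b$ and a square $x$, define a path $P(w,x)$ in $E$ starting at the lower left corner of $x$. For the letter $a$, follow the bottom edge of the current square and pass to its right neighbor. For the letter $b$, follow the left edge and pass to its upper neighbor. Let $\bar w\in Q$ be the image of $w$ under $a\mapsto\mathbf i$, $b\mapsto\mathbf j$. For $F\in\mathbb C^Q$ put $(\rho_wF)(x)=F(x\bar w)$. Define functions on $Q$ by
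\[
\xi_w(x)=\int_{P(w,x)}dh,\qquad I_w(x)=e^{-i\tau h(\widetilde P(0))}\int_{\widetilde P}\eta ,
\]
where $\widetilde P$ is any lift of $P(w,x)$ to $\widetilde E$. They satisfy
\begin{equation}\label{eq:cocycle}
\xi_{ww'}=\xi_w+\rho_w\xi_{w'},\qquad I_{ww'}=I_w+e^{i\tau\xi_w}\rho_wI_{w'} .
\end{equation}

A \emph{standard sequence} is given by $\{w_{-1},w_0\}=\{a,b\}$ and $w_{k+1}=w_k^{n_{k+1}}w_{k-1}$, with integers $n_k\ge1$. Every finite cutting sequence of a line of positive slope is a subword of $w_m$, for some standard sequence and all large $m$ \cite[Chapter 2]{Lo}. We have $|w_{k+2}|\ge2|w_k|$.

By induction, each consecutive pair $(u,v)=(w_k,w_{k-1})$ has two further properties. The elements $\bar u,\bar v$ generate $Q$. Also, the paths $P(uv,x)$ and $P(vu,x)$ are homotopic relative to their endpoints, so that $\xi_{uv}=\xi_{vu}$ and $I_{uv}=I_{vu}$.

The next lemma is a form of the known boundedness of the homological action for $E$ \cite{Fo,MY}. We write $\overline F$ for the mean of $F\in\mathbb C^Q$, and $F^\circ=F-\overline F$.

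\begin{lemma}\label{lem:bounded}
Let $(u,v)=(w_k,w_{k-1})$. Suppose that functions $F_w\in\mathbb C^Q$, indexed by the words in $u$ and $v$, satisfy $F_{ww'}=F_w+\rho_wF_{w'}$ and $F_{uv}=F_{vu}$. Then
\[
\|F^\circ_{w_l^n}\|=O(\|F_u^\circ\|+\|F_v^\circ\|)\qquad(l\ge k-1,\ n\ge0).
\]
In particular, $\xi_{w_l^n}=O(1)$ for all $l$ and $n$.
\end{lemma}

\begin{proof}
The relation $F_{uv}=F_{vu}$ reads $(1-\rho_v)F_u=(1-\rho_u)F_v$, and it passes to all later consecutive pairs. The functions of mean zero are the orthogonal sum of the odd functions and the lines spanned by the three non-trivial characters of $Q$. These subspaces are invariant, so we treat them separately.

On odd functions, $\rho_{w_l}$ is unitary with square $-1$. Hence $1-\rho_{w_l}$ multiplies norms by $\sqrt2$, and the relation shows that $\|F_{w_l}\|$ does not depend on $l$. The sum of four consecutive powers of $\rho_{w_l}$ is zero, so $\|F_{w_l^n}\|\le3\|F_{w_l}\|$.

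On the line of a non-trivial character, one of $\rho_u,\rho_v$ equals $-1$, say $\rho_u$. The relation then gives $F_w=(1-\rho_w)F_u/2$ for $w=u,v$, and hence for all $w$.

Finally, $\sigma$ preserves $dh$ and reverses the direction of every edge. So $\xi_a$ and $\xi_b$ have mean zero, and therefore so does every $\xi_w$.
\end{proof}

The twisted integrals are only a small perturbation of the untwisted ones over a bounded number of steps. We show that the errors do not accumulate. Put $A_k=I_{w_k}/|w_k|$.

\begin{lemma}\label{lem:balanced}
If $\tau$ is small, then for every standard sequence and every $k\ge0$ the values of $A_{k-1}$, $A_k$ and $A_{k+1}$ are non-zero, and the ratio of any two of them is $1+O(\tau)$.
\end{lemma}

\begin{proof}
Call level $k$ \emph{$(m,r)$-balanced} if $m\ne0$ and all values of $A_k$ and $A_{k-1}$ lie within $r|m|$ of $m$. Level $0$ is $(1,O(\tau))$-balanced. Suppose that level $k$ is $(m,r)$-balanced with $r\le1$, and put $(u,v)=(w_k,w_{k-1})$. Fix $L\ge2$. For now, implied constants are independent of $L$ and $r$.

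From $I_{uv}=I_{vu}$, \eqref{eq:cocycle} and the bound on $\xi$, we get
\[
(1-\rho_v)I_u-(1-\rho_u)I_v=O(\tau|m||u|).
\]
Only finitely many pairs of operators occur here. So there are $F_u,F_v$ within $O(\tau|m||u|)$ of $I_u,I_v$ for which the left side vanishes. Extend them to a family $F_w$ as in Lemma~\ref{lem:bounded}.

Let $w=w_l$ with $k\le l\le k+L$. It is a concatenation of at most $2|w|/|u|$ copies of $u$ and $v$. The prefix before any one of these copies is a product of at most $L$ powers of standard words, so $\xi$ is $O(L)$ on it. Therefore
\begin{equation}\label{eq:compare}
I_w=F_w+O(L\tau|m||w|).
\end{equation}
Put $e=(r+\tau)|m||u|$. Then $F_u=m|u|+O(e)$ and $F_v=m|v|+O(e)$. Means are additive under concatenation, so Lemma~\ref{lem:bounded} gives
\begin{equation}\label{eq:mean}
\overline{F_w}=m|w|+O(e|w|/|u|),\qquad F_w^\circ=O(e).
\end{equation}
In particular, all values of $A_l$ with $k-1\le l\le k+L$ equal $m(1+O(r+L\tau))$.

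Now take $w=w_{k+L}$ and $w'=w_{k+L-1}$. The matrix that counts the copies of $u,v$ in $w,w'$ has determinant $\pm1$, so
\[
\overline{F_w}\,|w'|-\overline{F_{w'}}\,|w|=\pm\big(\overline{F_u}\,|v|-\overline{F_v}\,|u|\big)=O(e|u|).
\]
Put $m'=\overline{F_w}/|w|$. By \eqref{eq:compare} and \eqref{eq:mean}, all values of $A_{k+L}$ and $A_{k+L-1}$ lie within
\[
O(e/|w'|+L\tau|m|)=O\big(2^{-L/2}(r+\tau)+L\tau\big)\,|m|
\]
of $m'$. Fix $L$ so large that the first term is at most $(r+\tau)|m|/8$. Next put $r=C_3\tau$, with $C_3$ so large that the whole bound is at most $r|m|/2$ and level $0$ is $(1,r)$-balanced. If $\tau$ is small, then $r\le1$ and \eqref{eq:mean} gives $|m'|\ge|m|/2$. So level $k+L$ is $(m',r)$-balanced. By induction, every level divisible by $L$ is balanced with the same $r$, and the lemma follows from the estimate for intermediate levels.
\end{proof}

\subsection{Proof of Theorem \ref{thm:escape}}

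\begin{proof}[Proof of Theorem~\ref{thm:escape}]
Lift a long straight segment of $X_N$ to $\widetilde E$. Suppose first that it has positive slope, and orient it upward. Let $w$ be its cutting sequence, so that $|w|$ is comparable to its length. Up to a bounded error, the integral of $\eta$ along the segment equals its integral along a lift of some $P(w,x)$. Regard $w$ as a subword of $w_m$ with $m$ large, and extend the lifted path accordingly.

The recursion for standard words parses $w_m$ as a tree. We call its nodes \emph{blocks}. A block of \emph{type} $l$ is a copy of $w_l$, and for $l\ge1$ its children have types $l-1$ and $l-2$. The \emph{density} of a block $B$ is $D(B)=|B|^{-1}\int_B\eta$. It is a value of $A_l$ multiplied by the value of $e^{i\tau h}$ at the start of $B$. By Lemmas~\ref{lem:bounded} and~\ref{lem:balanced}, the densities of a block and of any of its children have ratio $e^{O(\tau)}$. The same holds for two adjacent blocks whose types differ by at most one.

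Choose $k$ with $|w_k|\le|w|<|w_{k+1}|$. The word $w_m$ is a concatenation of blocks of types $k+1$ and $k$, in which no two blocks of type $k$ are adjacent. So $w$ meets at most three of these blocks. Let $D_*$ be the density of one of them.

The maximal blocks contained in $w$ partition $w$. Such a block has type $l\le k$, and its density is $D_*e^{O(\tau(k+1-l))}$. Its parent has type $l+1$ or $l+2$ and contains the first or the last letter of $w$. There are at most two such parents of each type. Hence the maximal blocks of type $l$ have total length at most
\[
\min(|w|,4|w_{l+1}|)=O\big(2^{-(k-l)/2}|w|\big).
\]
For small $\tau$ we can sum over $l$, and we obtain
\[
\int_{w}\eta=D_*|w|\Big(1+O\Big(\sum_{j\ge0}2^{-j/2}\big(e^{O(\tau(j+1))}-1\big)\Big)\Big)=D_*|w|\,(1+O(\tau)).
\]
Lemma~\ref{lem:balanced} also gives $|D_*|\ge e^{-O(\tau(k+1))}$, and $k=O(1+\log|w|)$. So $|\int_w\eta|\ge c\,|w|^{1-O(\tau)}$. Since $\eta$ has a Lipschitz primitive on the maximal abelian cover, the theorem follows for positive slopes once $N$ is large.

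For negative slopes, use $\omega=dx-dy$ and reflect $E$ in a horizontal line. This replaces $\mathbf j$ by $\mathbf j^{-1}$ and changes nothing in the argument. Horizontal and vertical segments are limits of the others, so they satisfy the same bound.
\end{proof}

\end{document}
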